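# Low temperature scaling of inverse square O(N) spin chains: a proof in two-loop order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove, for every $N\ge2$, that the susceptibility of the classical $O(N)$ chain with inverse square interaction lies between two constant multiples of $\xi\propto T^{1/(N-1)}\exp[2\pi^2/(N-1)T]$. This confirms the two-loop length scale of Hofstetter and Zwerger and corrects their susceptibility by a factor $T$. The spin correlation is shown to be comparable to $T\ln(1+\xi^2/x^2)$ at all distances. For $x\ll\xi$ we obtain its two-loop form with a bound on the remainder, including the lattice constant that normalizes $\xi$.

## 1 Introduction

Whether a ferromagnetic chain orders depends on the tail of its interaction. For couplings $x^{-(1+\sigma)}$ there is no transition if $\sigma>1$ [1], while order appears for $0<\sigma<1$ [2,3]. At $\sigma=1$ the symmetry decides: the Ising chain orders [4], and chains with $N\ge2$ components do not [5].

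Quantitative information on the latter case has come from perturbation theory. Kosterlitz [6] found the exponential growth of the susceptibility in one-loop order. The two-loop flow was given by Brézin, Zinn-Justin and Le Guillou [7]; see also [8]. Hofstetter and Zwerger [9] combined this flow with a scaling hypothesis and predicted
$$\chi\sim T^{-(N-2)/(N-1)}\exp[2\pi^2/(N-1)T].$$
On the rigorous side, Spohn and Zwerger [10] proved inverse square decay of correlations at fixed temperature, for $N\le4$ and assuming an initial logarithmic decay. Their bounds do not determine the dependence on $T$.

The same model describes a dissipative rotor and, for $N=2$, the single-electron box [11]. Its continuum version is the spherical brane, for which Lukyanov and Zamolodchikov [12] proposed exact solutions. They identify the inverse susceptibility with the renormalization group scale, so the prefactor proved below is implicit in their conjectural treatment. For the analogous nearest neighbour $O(4)$ model in two dimensions, sharp mass asymptotics have recently been obtained [13]. We do not use that work.

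Our purpose is twofold. We first derive the two-loop flow for all $N\ge2$, with errors summable over all scales up to $\xi$. We then pass through the strong coupling region, uniformly in $T$, which removes the scaling hypothesis. The tools are reflection positivity [3], integration by parts in the spirit of [14], a diamagnetic inequality [15], the classical Bogoliubov inequality [16] and complex rotations [17]. The main new step is an induction on the concentration of the block spin length.

## 2 Nonperturbative flow in two-loop order

### a) Model and definitions

Consider unit vectors $\mathbf S_x\in\mathbb R^N$ on a ring of $L$ sites, with the energy of [9],
$$H_{cl}=-\sum_{x\ne y}\Big[\frac L\pi\sin\frac{\pi(x-y)}L\Big]^{-2}\mathbf S_x\cdot\mathbf S_y .\tag{1}$$
Let $\mu_L$ be the Gibbs measure at temperature $T$, and let $\mu$ be any limit point as $L\to\infty$ through powers of two. Put $g(x)=\mu(\mathbf S_0\cdot\mathbf S_x)$, $\chi=T^{-1}\sum_xg(x)$ and $n=N-1$. With $\gamma_E$ Euler's constant, define
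$$\xi=\frac{e^{-\gamma_E}}{2\pi}\Big(\frac T{2\pi^2}\Big)^{1/n}\exp\frac{2\pi^2}{nT}.\tag{2}$$
We write $A\asymp B$ if $A/B$ lies between two positive constants.

**Theorem.** *Fix $N\ge2$ and $T_0<\infty$. For $T\le T_0$ and $x\ge1$, with constants depending only on $N$ and $T_0$,*
$$\chi\asymp\xi,\tag{3}$$
$$g(x)\asymp T\ln(1+\xi^2/x^2).\tag{4}$$
*If $X=n\ln(\xi/x)\ge1$, then*
$$\frac{2\pi^2}{T}\,g(x)=X+\ln X+O(X^{-1/3}+x^{-2}).\tag{5}$$

Set $b=2\pi/T$, $\varphi=\sqrt b\,\mathbf S$, $G=bg$ and $J(x)=1/\pi x^2$ with $J(0)=0$. The weight becomes $\exp[-\frac12(\varphi,K\varphi)]$, where $(Kf)_x=\sum_yJ(x-y)(f_x-f_y)$, periodized on the ring. The potential kernel, satisfying $KU=-\delta_0$, is
$$U(x)=\int_{-\pi}^{\pi}\frac{dk}{2\pi}\frac{1-\cos kx}{|k|-k^2/2\pi}=\frac1\pi\int_0^{2\pi|x|}\frac{1-\cos y}y\,dy=\frac{\ln2\pi|x|+\gamma_E}\pi+O(x^{-2}).\tag{6}$$
For any field we write $\varphi(w)=\sum_xw_x\varphi_x$, and $\nabla$ denotes a lattice difference. Four standard facts will be used.

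*Positivity.* For nonnegative couplings and fields, every monomial in the spin components has nonnegative expectation. This follows by expanding the weight, and the couplings may depend on the component.

*Reflection positivity* [3]. Since $J$ is a positive mixture of exponentials, $\mu_L$ is reflection positive through sites and through bonds, also in a uniform field. Consequently $G(x)$ decreases with $|x|$, and Gaussian domination holds:
$$\mu_L(e^{\varphi^\alpha(w)})\le e^{(w,K^{-1}w)/2}\qquad\text{if }\textstyle\sum w=0.$$
We also have the chessboard estimate. Divide the ring into an even number $k$ of equal blocks, with reflection positivity at all block boundaries, and let $Z_j\ge0$ depend on block $j$. Then $\langle\prod Z_j\rangle\le\prod\langle Z_j^\sharp\rangle^{1/k}$, where $Z^\sharp$ is the product of the $k$ successive reflections of $Z$.

*Ward identity.* For isotropic couplings $J'_{xy}$ let $L_f^{\alpha\beta}=\sum_xf_x(\varphi_x^\beta\partial_x^\alpha-\varphi_x^\alpha\partial_x^\beta)$. Integration by parts gives
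$$\langle L_f^{\alpha\beta}Z\rangle=\langle ZI_f^{\alpha\beta}\rangle,\qquad I_f^{\alpha\beta}=\sum_{x,y}J'_{xy}(f_x-f_y)\varphi_x^\alpha\varphi_y^\beta .\tag{7}$$

*Diamagnetic inequality.* If $J'>0$ and $a_{xy}$ is antisymmetric, then
$$\Big\langle\Big(\sum_{x,y}a_{xy}\varphi_x^1\varphi_y^2\Big)^2\Big\rangle\le\sum_{x<y}\frac{a_{xy}^2}{J'_{xy}}\langle\varphi_x\cdot\varphi_y\rangle .\tag{8}$$
Indeed, put $\zeta=\varphi^1+i\varphi^2$ and multiply $\bar\zeta_x\zeta_y$ in the energy by $e^{i\epsilon a_{xy}/J'_{xy}}$. The expansion of the partition function in $\zeta,\bar\zeta$ consists of nonnegative terms times phases. It is therefore maximal at $\epsilon=0$, and its second derivative there yields (8).

### b) Block spins and the induction over scales

Scales will always be powers of two. Let $\Lambda_s(x)=(s-|x|)_+/s^2$, $u^s=\Lambda_s*\varphi$ and $R^s=|u^s|^2$. Then $R^1=b$ and
$$u_x^{2s}=\tfrac14u_{x-s}^s+\tfrac12u_x^s+\tfrac14u_{x+s}^s .\tag{9}$$
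In a translation invariant state this implies
$$\langle R^s\rangle-\langle R^{2s}\rangle=\tfrac14\langle|u_s^s-u_0^s|^2\rangle+\tfrac1{16}\langle|u_{2s}^s-u_0^s|^2\rangle .\tag{10}$$
For one free component with covariance $K^{-1}$, the right side equals $c_s=U_{2s}(0)-U_s(0)$, where $U_s=U*\Lambda_s*\Lambda_s$. Here $c_s\asymp1$ and $U_s(0)=\pi^{-1}\ln s+O(1)$.

Define the running stiffness by
$$b_1=b,\qquad b_{2s}=b_s-nc_s\Big(1+\frac1{\pi b_s}\Big).\tag{11}$$
Let $b_*$ be a large constant. Assume for now that $b\ge b_*$, and let $s_*$ be the last scale with $b_s\ge b_*$. Until the end of part c), no constant depends on $b_*$. One step of (11) changes $\pi b_s-\ln b_s$ by $-\pi nc_s+O(b_s^{-2})$, so
$$\pi b_s-\ln b_s=\pi b-\ln b-\pi nU_s(0)+O(1/b_s).\tag{12}$$

Let $\ell_s$ be the power of two in $[sb_s^{20},2sb_s^{20})$. For large $b_*$ the quantity $sb_s^{20}$ increases with $s$. Divide the ring into blocks $B$ of length $\ell_s$. Put $F_B=\ell_s^{-1}\sum R_x^s$, where the sum is over those $x$ for which $R^s_x$ depends only on spins in $B$. We shall prove, for all $s\le s_*$,
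$$\limsup_L\frac{\ell_s}L\ln\mu_L\big(e^{\lambda\sum_B(F_B-b_s)}\big)\le|\lambda|\,b_s^{-1/3}\qquad(|\lambda|\le b_s^{-2}).\tag{$H_s$}$$
The case $s=1$ is trivial.

By (9), $\sum_xR_x^s$ decreases with $s$. Two grids shifted by half a block cover all sites. Thus $(H_{s'})$ and the Schwarz inequality give, for $s\ge s'$,
$$\limsup_LL^{-1}\ln\mu_L\big(e^{\theta\sum_xR_x^s}\big)\le4\theta b_{s'}\qquad\big(0\le\theta\le b_{s'}^{-2}/2\ell_{s'}\big).\tag{13}$$

**Tilted states.** Fix $1<s\le s_*$, assume $(H_{s'})$ for $s'<s$, and write $\ell=\ell_s$. For $|\lambda|\le b_s^{-2}$ let $\nu_L\propto e^{\lambda\sum F_B}\mu_L$.

The tilt changes the couplings by $\delta J_{xy}$. This vanishes for $|x-y|\ge2s$ and otherwise satisfies $|\delta J|\le2/s\ell\le J/2$. Hence $\nu_L$ is ferromagnetic. It is also reflection positive at block boundaries. Let $\nu$ be a limit point and $\langle\cdot\rangle$ its average over translations.

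We have $\limsup\mu_L(e^{2|\lambda|\sum F_B})^{\ell/L}\le C$. For $s<16$ this follows from $F_B\le b$, and otherwise from (13) with $s'=s/16$. Suppose $Z\ge0$ depends on an interval of length at most $\ell$. The chessboard estimate for $\nu_L$ with double blocks, followed by the Schwarz inequality, gives
$$\nu(Z)\le C\limsup_L\mu_L\big((Z^\sharp)^2\big)^{\ell/L}.\tag{14}$$

Now fix a scale $r\le s$. Put $\gamma=b_r$ and let $q$ be the power of two in $[\gamma^{10},2\gamma^{10})$. Note that $\ell\ge r\gamma^{20}$. We write $Z\prec A$, or $Z=O_\prec(A)$, if $\|Z\|_p\le C_{p,\epsilon}\gamma^\epsilon A$ for all $p<\infty$ and $\epsilon>0$. The estimates in the rest of part b) hold at every position, for every translate of $\nu$.

**Increments.** Call $w$ an *atom* if it is supported on an interval $I$, with $\sum w=0$ and $|w|\le1/|I|$. Then
$$(w,f)^2\le\pi\sum_{x,y\in I}J(x-y)(f_x-f_y)^2.$$
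A sum $w^\sharp$ of $k$ disjoint atoms therefore has $(w^\sharp,K^{-1}w^\sharp)\le2\pi k$. Apply (14) to $e^{\pm\varphi^\alpha(w)}$ and use Gaussian domination. This gives
$$\|\varphi(w)\|_p\le C_p\qquad\text{for atoms with }|I|\le\ell .\tag{15}$$
By telescoping, $u_x^\rho-u_y^{\rho'}\prec1$ if $rq^{-9}\le\rho,\rho'\le rq$ and $|x-y|\le Crq$. Also $\|u^{\rho'}_x-u^\rho_x\|_p\le C_p\ln(\rho/\rho')$ for every $\rho'<\rho\le rq$.

**Length of the block spins.** Let $t$ and $\rho$ be scales with $rq^{-9}\le t\le rq^{-3}$ and $tq^3\le\rho\le rq$. Let $w$ be supported on an interval of length $8\rho$, with $|w|\le C/\rho$ and $|\nabla w|\le C/\rho^2$. We claim that
$$\sum_xw_x(R_x^t-b_t)\prec\gamma^{-1/3}.\tag{16}$$

Note that $b_t=\gamma+O(\ln\gamma)$. Consider $S=\sum_B\ell_tw_B(F_B-b_t)$, summed over the blocks of scale $t$, with $w_B$ the mean of $w$ on $B$. Insert $Z=e^{\pm\gamma S}$ in (14) and apply the chessboard estimate to $\mu_L$. The coefficients of the $F_B$ are $O(\gamma^{-9})$, so $(H_t)$ applies and yields
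$$\nu(e^{\pm\gamma S})\le Ce^{C\gamma^{2/3}}.$$
Hence $S\prec\gamma^{-1/3}$. Taking $w=\Lambda_\rho$ and using (15), we deduce $R_x^t\prec\gamma$. The left side of (16) then differs from $S$ by $O_\prec(\gamma\ell_t/\rho+\gamma t/\ell_t)$, which proves the claim.

For $rq^{-6}\le\rho\le rq$, choose $t=\max(1,\min(\rho,r)/q^3)$ and $w=\Lambda_\rho(\cdot-x)$. Then
$$|u^t(w)|^2=R^t(w)-\sum_yw_y|u_y^t-u^t(w)|^2.$$
For $t=1$ we have $R^t=b$ and $u^t(w)=u^\rho_x$. For $t>1$, (15) gives $u^t(w)-u^\rho_x\prec t/\rho$. In both cases,
$$R_x^\rho=\gamma+O_\prec(1).\tag{17}$$

Finally, telescope with (9) over the scales $\rho'<\rho$, using $\|u^{\rho'}\|_p\le C_p(\sqrt\gamma+\ln(\rho/\rho'))$. Each step carries a factor $\rho'$, so the sum is geometric. For summable $w$ and $A$ we obtain
$$\varphi(w)-u^\rho(w)\prec\sqrt\gamma\,\rho\|\nabla w\|_1,\qquad\sum_{x,y}A_{xy}\big(\varphi_x^\alpha\varphi_y^\beta-u_x^{\rho,\alpha}u_y^{\rho,\beta}\big)\prec\gamma\rho\|\nabla A\|_1 .\tag{18}$$

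### c) Details of the two-loop step

Set $t=\max(1,r/q^3)$, $m=u_0^{rq}$ and $M=|m|^2=\gamma+O_\prec(1)$. The vector $m$ serves as the local direction of order.

**Reduction of the Ward identity.** Let $\rho$ be $r$ or $t$. Consider a dipole
$$v=\Lambda_\rho(\cdot-x_0)-\Lambda_\rho(\cdot-x_1),\qquad |x_0|,|x_1|\le r\gamma,$$
and put $d=\rho+|x_0|+|x_1|$. By (6), the solution $f=-U*v$ of $Kf=v$ satisfies
$$\begin{gathered}\|\nabla f\|_\infty+\|\nabla^2f\|_1\le C/\rho,\qquad\|f\|_\infty+\|\nabla f\|_1\prec1,\\ |f_y|+|y||\nabla f_y|\le Cd/|y|\quad(|y|\ge2d).\end{gathered}\tag{19}$$
This decay suffices to extend (7) to $f$ by removing a smooth cutoff.

Let $A_{xy}=J(x-y)(f_x-f_y)1_{|x-y|>\rho/q}$. Summing (19) over dyadic ranges of $|x-y|$ gives
$$\|A\|_1\prec1,\qquad\|\nabla A\|_1\prec q/\rho,\qquad\sum_{\max(|x|,|y|)>D}|A_{xy}|\prec d/D\quad(8d\le D\le rq).\tag{20}$$
By positivity, $\sum_{|z|\le y}\langle\varphi_0\cdot\varphi_z\rangle$ is at most $Cy$ times $\langle R\rangle$ on a scale comparable to $y$. Since $\langle R\rangle$ decreases with the scale, this sum is $\prec y\gamma$ for $y\ge\max(1,\rho/q)$.

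Let $u=u^{\max(1,\rho/q^3)}$. We record five small errors.

1. By (8), the bonds with $|x-y|\le\rho/q$ contribute to $I_f$ a term of mean square $\prec\|\nabla f\|_2^2\,\gamma\rho/q\prec\gamma/q$.
2. By (8), the couplings $\delta J$ contribute a term of mean square $\prec\ell^{-2}\|f\|_2^2\,s\gamma\prec\gamma^{-18}$.
3. By (18), replacing $\varphi$ by $u$ in the remaining part of $I_f$ costs $O_\prec(\gamma q^{-2})$.
4. The function $\sum_yA_{xy}$ differs from $v_x$ by at most $C/q$ in $\ell^1$, and $u(v)-\varphi(v)\prec\sqrt\gamma\,q^{-3}$.
5. By (18) and (19), $L_f^{\alpha\beta}m\prec\gamma^{3/2}/q$.

Write $\psi=u-m$ and $\sigma=m\cdot\psi$. Then
$$2\sigma_x=|u_x|^2-M-|\psi_x|^2.$$
By (15) and (17), $\psi_x\prec1$ and $\sigma_x\prec1$ for $|x|\le rq$. The same argument gives $m\cdot\varphi(v)\prec1$. For arbitrary $x$ we have $\psi_x\prec\sqrt\gamma$ and $\sigma_x\prec\gamma$. Thus (20) implies
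$$Q=\sum_{x,y}A_{xy}\psi_x\sigma_y\prec1.$$

Let $\mathcal D^\alpha=\sum_\beta m^\beta L_f^{\alpha\beta}$, so that $\mathcal D^\alpha\varphi_x=f_x[(m\cdot\varphi_x)e_\alpha-\varphi_x^\alpha m]$. Apply (7) to $m^\beta Z$, sum over $\beta$ and substitute $u=m+\psi$. For every local polynomial $Z\prec1$ we find
$$\big\langle Z\,[M\varphi^\alpha(v)-m^\alpha\,m\cdot\varphi(v)+Q^\alpha]\big\rangle=\langle\mathcal D^\alpha Z\rangle+O_\prec(\gamma^{-4}).\tag{21}$$
In particular,
$$\langle Z\varphi^\alpha(v)\rangle=\gamma^{-1}\langle\mathcal D^\alpha Z\rangle+O_\prec(\gamma^{-1/2}).\tag{22}$$
Now $\sum_\alpha\mathcal D^\alpha\varphi^\alpha(v)=n\,m\cdot\varphi(fv)$, and $\varphi(fv)=(f,v)m+O_\prec(1)$ by (15). This gives the one-loop relation
$$\langle|\varphi(v)|^2\rangle=n(f,v)+O_\prec(\gamma^{-1/2}).\tag{23}$$

**The next order.** Assume $r\ge q^3$. From now on $u=u^t$ and $R=R^t$, and $\psi,\sigma$ are formed with this $u$.

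For a dipole potential $f$ of either scale, put $\bar f=\Lambda_t*f$ and $\omega_x=\sum_{|y-x|\le t}|\nabla f_y|$. By (15),
$$\varphi\big(f\Lambda_t(\cdot-x)\big)=\bar f_xu_x+O_\prec(\omega_x).$$
Together with item 5, this gives for $|x|\le r\gamma$
$$\begin{aligned}\gamma^{-1}\mathcal D^\alpha\psi_x^\beta&=\bar f_x(\delta_{\alpha\beta}-m^\alpha m^\beta/\gamma)+O_\prec(\gamma^{-1/2}),\\ \gamma^{-1}\mathcal D^\alpha\sigma_x&=-\bar f_x\psi_x^\alpha+O_\prec(\gamma^{-1/2}+\omega_x),\\ \gamma^{-1}\mathcal D^\alpha R_x&\prec\omega_x .\end{aligned}\tag{24}$$

Let $h=\Lambda_r(\cdot-jr)-\Lambda_r$ with $j=1$ or $2$, and let $f=-U*h$. In (21) take $v=h$ and $Z=(2-M/\gamma)\varphi^\alpha(h)$, and sum over $\alpha$. Since $(2-M/\gamma)M=\gamma+O_\prec(1/\gamma)$, we obtain
$$\langle|\varphi(h)|^2\rangle=n(f,h)+\frac1\gamma\big\langle n\sigma(fh)-Q\cdot\varphi(h)+\sigma(h)^2\big\rangle+O_\prec(\gamma^{-2}).\tag{25}$$

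Translation invariance and (15) show that $\langle m\cdot u_x\rangle$ is constant for $|x|\le r\gamma$, up to $O_\prec(\gamma^{-8})$. In this region $\langle\sigma_x\rangle$ therefore equals a constant $\bar\sigma\prec1$, with the same accuracy. Using (23) for dipoles of scale $t$, we also get
$$\langle\psi_x\cdot\psi_y\rangle=n\Gamma(x-y)+O_\prec(\gamma^{-1/2}),\qquad\Gamma(z)=\Gamma(0)+U_t(0)-U_t(z),\tag{26}$$
with $\Gamma(0)\prec1$.

By (20), restricting $Q$ to $|x|,|y|\le r\gamma$ costs $O_\prec(1/\gamma)$. Apply (22), (24) and (26), and symmetrize in $x,y$. Up to $O_\prec(\gamma^{-1/2})$,
$$\begin{aligned}\langle Q\cdot\varphi(h)\rangle&=n\sum_{x,y}A_{xy}\big[f_x\bar\sigma-f_y\Gamma(x-y)\big]\\&=n\bar\sigma(f,h)+\frac n2\sum_{x,y}J(x-y)(f_x-f_y)^2\Gamma(x-y).\end{aligned}\tag{27}$$
The first term cancels $\langle n\sigma(fh)\rangle$ in (25).

Next, $2\sigma(h)=R(h)-W$, where
$$W=\sum_xh_x|\psi_x|^2=\sum_xh_x(u_x-u_0)\cdot(\psi_x+\psi_0).$$
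To evaluate $\langle WZ\rangle$, apply (22) to the factor $u_x-u_0$. Its dipole potential has $\bar f_y=\Gamma(y-x)-\Gamma(y)$. Since $\bar f_x+\bar f_0=0$, the derivative of $\psi_x+\psi_0$ does not contribute.

For $Z=R(h)$, the last line of (24) and $\sum|h_y|\omega_y\prec t/r$ give $\langle WR(h)\rangle\prec\gamma^{-1/2}$. For $Z=W$, we have
$$\gamma^{-1}\mathcal D^\alpha W=2\sum_yh_y\bar f_y\psi_y^\alpha+O_\prec(\gamma^{-1/2}).$$
Hence, up to $O_\prec(\gamma^{-1/2})$,
$$\langle W^2\rangle=2n\sum_{x,y}h_xh_y\big[\Gamma(x-y)^2-\Gamma(y)^2\big]=2n\sum_{x,y}h_xh_y\Gamma(x-y)^2 .\tag{28}$$
Finally, $R(h)^2\prec\gamma^{-2/3}$ by (16).

The average on the right of (25) is thus $n\Xi+O_\prec(\gamma^{-1/2})$, where
$$\Xi=\frac12\sum_{x,y}h_xh_y\Gamma(x-y)^2-\frac12\sum_{x,y}J(x-y)(f_x-f_y)^2\Gamma(x-y).\tag{29}$$
Adding a constant $c\prec1$ to $\Gamma$ changes $\Xi$ by
$$c\,[(h,\Gamma*h)-(f,h)]\prec t/r.$$
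The weights $|h_xh_y|$ and $J(x-y)(f_x-f_y)^2$, summed at fixed $z=x-y$, are $O(\min(1/r,r/z^2))$. By (6), we may therefore replace $\Gamma(z)$ by $-\pi^{-1}\ln(|z|/r)$ and the sums by integrals. The error is $O_\prec(1/q)$, because $t/r=q^{-3}$ and $r\ge q^3$.

In units $r=1$ we have $\hat f=\hat h/|k|$, and for $k\neq0$
$$\int\ln^2|z|\,e^{ikz}dz=\frac{2\pi}{|k|}(\ln|k|+\gamma_E),\qquad\int(1-\cos kz)\frac{\ln|z|}{\pi z^2}\,dz=|k|(1-\gamma_E-\ln|k|).$$
The logarithms cancel, leaving $\Xi=(f,h)/\pi+O_\prec(1/q)$. Therefore
$$\langle|\varphi(h)|^2\rangle=n(f,h)\Big(1+\frac1{\pi\gamma}\Big)+O_\prec(\gamma^{-3/2}).\tag{30}$$

**Closing the induction.** Insert (30) in (10), sum over $r<s$, and compare with (11). The errors add up to at most $C\sum_{r<s} b_r^{-7/5}\le Cb_s^{-2/5}$. There are $O(\ln b)$ scales with $r<q^3$. For these, (23) gives a total error $O(b^{-2/5})$. Hence
$$\langle R^s\rangle=b_s+O(b_s^{-2/5}).\tag{31}$$
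By (17), the same estimate holds for $\nu(F_B)$, since only a fraction $O(s/\ell)$ of the sites is omitted.

The $\lambda$-derivative of the expression under the limsup in $(H_s)$ is $\nu_L(F_B)-b_s$. Every limit point obeys the estimate just proved. Integrating in $\lambda$ thus bounds the left side of $(H_s)$ by $C|\lambda|b_s^{-2/5}$. This proves $(H_s)$ once $b_*$ is large enough.

### d) The strong coupling region

Fix such a $b_*$, and put $s_*=1$ if $b<b_*$. Constants may now depend on $b_*$ and $T_0$. By (12) and (31), $s_*\asymp\xi$ and $\mu(R^{s_*})\asymp1$.

**Response to a field.** Let
$$p(H)=\lim_LL^{-1}\ln\mu_L\big(e^{H\sum_x\varphi_x^1}\big).$$
This function is convex, even and nonnegative. Let $\mu_H$ be a limit state in the field $H\ge0$, with $\mu_0=\mu$. For vector valued $w$, the chessboard estimate with single sites gives
$$\ln\mu_H\big(e^{\sum w_x\cdot\varphi_x}\big)\le\sum_{x:\,w_x\ne0}p(H+|w_x|).\tag{32}$$

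Take $\theta=c/\xi$ in (13), and use $H|u|\le H^2/4\theta+\theta|u|^2$ with $u=u^{s_*}$. This gives $p(H)\le C\xi H^2$ for $H\ge\theta$. Convexity covers smaller $H$. Thus
$$p(H)\le\epsilon H+\eta H^2\qquad(H\ge0)\tag{33}$$
holds with a constant $\epsilon=\epsilon_0$ and with $\eta=\eta_0\asymp\xi$, where we may take $\eta_0\ge\epsilon_0^2$.

We now improve (33) by iteration. Assume it for some $\epsilon\le\epsilon_0$ and $\eta\ge\eta_0$. Choose a scale $s\in[\eta/\epsilon^2,2\eta/\epsilon^2)$, and set $H=\epsilon/\kappa s$ with a large constant $\kappa\ge\epsilon_0^2$.

Taking $w=\pm e_\alpha\Lambda_s/\epsilon$ in (32) gives $\mu_H(R^s)\le C\epsilon^2$. Hence the magnetization $\mathfrak m=\mu_H(\varphi_0^1)$ is at most $C\epsilon$. By positivity, $\sum_{|z|\le y}\mu_H(\varphi_0\cdot\varphi_z)\le C\epsilon^2y$ for $y\ge s$. Consequently
$$E(k)=\sum_zJ(z)(1-\cos kz)\,\mu_H(\varphi_0\cdot\varphi_z)\le C\epsilon^2|k|\qquad(|k|\le1/s).$$

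The Bogoliubov inequality [16] follows from (7), with the field term included, and the Schwarz inequality. It states that the structure factor of $\varphi^2$ is at least $\mathfrak m^2/(E(k)+H\mathfrak m)$. It yields
$$C\epsilon^2\ge\mu_H(R^s)\ge c\int_0^{1/s}\frac{\mathfrak m^2\,dk}{\epsilon^2k+\epsilon H}\ge c\,\frac{\mathfrak m^2}{\epsilon^2}\ln\kappa .$$
Choose $\kappa$ so large that $\mathfrak m\le\epsilon^2/2\epsilon_0$. Convexity gives $p(H')\le\mathfrak mH'$ for $H'\le H$. For $H'>H$, (33) gives $p(H')\le(\kappa s+\eta)H'^2$. So (33) holds again with
$$(\epsilon,\eta)\mapsto(\epsilon^2/2\epsilon_0,\;C\eta/\epsilon^2).$$

After $j$ steps, $\epsilon_j=2\epsilon_02^{-2^j}$ and $\eta_j\le C\xi\epsilon_j^{-3}$. For $\xi H\le1$, choose $j$ with $c(\xi H)^{2/7}\le\epsilon_j\le C(\xi H)^{1/7}$. For $\xi H>1$, use $j=0$. We obtain
$$p(H)\le CH\big[(\xi H)^{1/7}+\xi H\big].\tag{34}$$

**Upper bound on correlations.** Let $D$ be an integer equal to a large constant times $\xi$, up to rounding, and let $z\ge D$. Define
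$$\vartheta(x)=\ln\frac{|x-z-iD|}{|x-iD|},\qquad d(x)=\min(|x-iD|,|x-z-iD|),$$
$$\mathcal K(x,y)=\frac{\cosh(\vartheta(x)-\vartheta(y))-1}{2\pi(x-y)^2}.$$
The kernel $\mathcal K$ extends smoothly and nonnegatively to the diagonal. It satisfies
$$|\partial_x^i\partial_y^j\mathcal K|\le C\,d(x)^{-1-i}d(y)^{-1-j}\qquad(i,j\le1).\tag{35}$$
For $|x-y|\le\frac12\max(d(x),d(y))$ this follows from $|\vartheta^{(k)}|\le C_kd^{-k}$. Otherwise it follows from
$$e^{|\vartheta(x)-\vartheta(y)|}\le\Big(1+\frac{|x-y|}{d(x)}\Big)\Big(1+\frac{|x-y|}{d(y)}\Big).$$

Following [17], make the complex rotation $\zeta\to e^{-\vartheta}\zeta$, $\bar\zeta\to e^\vartheta\bar\zeta$ and take absolute values. A cutoff on $\vartheta$ can be removed since $\sum J|\sinh(\vartheta(x)-\vartheta(y))|<\infty$. With $w=1_{[0,D)}/D$ and $w'=w(\cdot-z)$, this gives
$$\mu\big(\zeta(we^\vartheta)\bar\zeta(w'e^{-\vartheta})\big)\le\mu\big(|\zeta(w)||\zeta(w')|e^{V}\big),\qquad V=\sum_{x,y}\mathcal K(x,y)\,\mathrm{Re}\,\bar\zeta_x\zeta_y .\tag{36}$$
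Including the diagonal in $V$ only increases the right side. By monotonicity of $G$, the left side is at least $c(z/D)^2G(z+D)$. By (32) and (34), the fourth moments of $\zeta(w)$ and $\zeta(w')$ are bounded. It remains to bound $\mu(e^{2V})$.

Partition $\mathbb Z$ into intervals $I_i$ of lengths $d_i$, with $d(x)\asymp d_i$ on $I_i$. A bounded number of the $d_i$ lie in each dyadic range. Let $w_{i,x}=1_{I_i\cap(-\infty,x]}/d_i$. Let $\pi_i$ be the average of the uniform measure on $I_i$ and the point mass at its right end. Summation by parts with (35), followed by the Schwarz inequality, gives
$$2V\le C\Big(\sum_i\int\pi_i(dx)|\zeta(w_{i,x})|\Big)^2\le\sum_i\tau_i\int\pi_i(dx)|\zeta(w_{i,x})|^2,\qquad\tau_i=C(d_i/D)^{1/7}.$$

By Jensen's inequality we may fix one point $x_i$ in each interval. Linearize the squares with independent standard Gaussian vectors $y_i\in\mathbb R^2$. By (32) and (34), interval $i$ then contributes to the exponent at most
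$$d_i\,p\big(\sqrt{2\tau_i}\,|y_i|/d_i\big)\le C(\xi/D)^{1/7}(D/d_i)^{3/49}(1+|y_i|^2).$$
For large $D/\xi$ these coefficients are below $1/4$, and they are summable in $i$. Hence $\mu(e^{2V})\le C$, uniformly in $z$ and $T$. Therefore
$$G(z)\le C\xi^2/z^2\qquad(z\ge2D).\tag{37}$$

**Lower bound on correlations.** Let $\Phi_+=\sum_{z<x\le2z}\varphi_x^1$, and let $\Phi_-$ be its mirror image under $x\mapsto1-x$. Put $Y=\Phi_+\Phi_-$ and $\epsilon=J(4z)$.

Multiplying the weight by $e^{-\epsilon Y}$ leaves all couplings nonnegative. Thus $\mu(Ye^{-\epsilon Y})\ge0$. The function $y(1-e^{-\epsilon y})$ is nonnegative, and is at least $\epsilon y^2/2$ for $|y|\le z^2$. Reflection positivity now gives
$$z^2G(2z)\ge\mu(Y)\ge\mu\big(Y(1-e^{-\epsilon Y})\big)\ge\frac\epsilon2\,\mu\big(\Phi_+^21_{|\Phi_+|\le z}\big)^2 .$$

For $z\ge4s_*$, positivity gives $\mu(\Phi_+^2)\ge czs_*\mu(R^{s_*})\ge cz\xi$. With $\theta=(z/\xi)^{1/8}$, (32) and (34) give $\mu(e^{\pm\theta\Phi_+/z})\le C$. The truncation therefore removes at most $Cz^2e^{-\theta/2}$, which is negligible for large $z/\xi$. Hence
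$$G(z)\ge c\,\xi^2/z^2\qquad(z\ge C\xi).\tag{38}$$

### e) Correlation function and susceptibility

It remains to treat distances $1\le x\le s_*$, where we may assume $s_*>1$. Use part c) with $\lambda=0$ and $r\le x<2r$.

For $t>1$, monotonicity places $G(x)$ between the two values $\mu(u_0^t\cdot u^t_{x\pm2t})$. For $t=1$, $G(x)$ is itself $\mu(u^t_0\cdot u^t_x)$. In both cases (23) and (31) give
$$G(x)=b_t+nU_t(0)-nU(x)+O(\gamma^{-1/3}).$$
Substituting (12), (6) and (2), we find
$$\pi G(x)=X+\ln(\pi b_t)+O(\gamma^{-1/3}+x^{-2}).\tag{39}$$
By (12), $\pi b_t=X+O(\ln\gamma)$, and $b_t=\gamma+O(\ln\gamma)$. This proves (5) and (4) for large $X$.

For $x\asymp\xi$, monotonicity together with (38), (39) and $G(2s_*)\le\mu(R^{s_*})$ gives $G(x)\asymp1$. This proves (4) there, and (5) for bounded $X$. The bounds (37) and (38) complete (4).

Summing (4) over $x$, and using $1/T\le C\xi$ for the term $x=0$, we arrive at
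$$\chi(T)\asymp T^{\frac1{N-1}}\exp\Big(\frac{2\pi^2}{(N-1)T}\Big).$$
The theorem is proved.

## 3 Discussion

The result confirms the two-loop coefficient and the length scale of [9], for abelian and non-abelian symmetry alike. Since $T_0$ is arbitrary, it also shows that $\chi$ is finite and that $g(x)\asymp x^{-2}$ at every fixed temperature, for every $N\ge2$.

The susceptibility differs from the prediction of [9] by one power of $T$. The scaling form $g=f(x/\xi)$ assumed there would make $g(\xi)$ of order one, whereas (4) gives $g(\xi)\asymp T$. The field and the temperature renormalize with the same factor, so it is $g/T$ that scales. Equation (4) also agrees in order of magnitude, uniformly in $T$, with the relation $g(x)\propto T\chi^2/x^2$ conjectured in [10].

This changes the comparison with quantum spins. Haldane's solution [18] of the spin-1/2 ferromagnet has the prefactor $T^{-1/2}$, while the classical Heisenberg chain has $T^{+1/2}$. The two prefactors therefore do not coincide. A heuristic explanation is that quantum magnons behave classically only beyond a thermal length of order $1/T$. Using this length as the cutoff in (2) supplies the missing factor.

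We have not proved that $\chi/\xi$ converges as $T\to0$. That would require control of the continuum limit in the strong coupling region, where our estimates lose constant factors. Since (5) fixes the normalization of $\xi$, such a limit could be compared directly with the exact solutions proposed in [12].
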